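\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{rmk}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\bM}{\mathbb M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cA}{\mathcal A}
\newcommand{\bt}{\mathbf t}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bv}{\mathbf v}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sur}{Sur}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\coker}{coker}
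\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\SN}{SN}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title{Macdonald polynomials and twisted products of $p$-adic random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Macdonald measures with $t=1/p$ and arbitrary $q\in(0,1)$ are universal limit laws for the singular numbers of $p$-adic random matrices. The matrices are products $A_0DA_1DA_2\cdots$, where each $A_i$ is a matrix over $\Z_p$ with independent entries, reweighted by a power of its determinant, and $D=\diag(1,\ldots,1,z,\ldots,z)$ contains an indeterminate. At $z=1$ these are the products governed by Hall-Littlewood polynomials, and we also find the joint law of the singular numbers before and after this substitution.

As an application we compute the Lyapunov exponents of the twisted product of iid Haar matrices in large dimension, in terms of the zeros of the Hahn-Exton $q$-Bessel function. The proofs go through a count of coherent sheaves on the projective line over $\Z_p$, which is a mixed-characteristic version of a theorem of Mellit.
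\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Macdonald polynomials.}

The \emph{Macdonald polynomials} $P_\la(\bx;q,t)$ and their dual normalizations $Q_\la(\bx;q,t)$ are symmetric functions indexed by integer partitions $\la$ and depending on two parameters. They become Schur polynomials at $q=t$ and Hall-Littlewood polynomials at $q=0$. Write $\bt=(1,t,t^2,\ldots)$. For $0\le q<1$ and $0<t,v<1$, normalizing the weights $P_\la(\bt;q,t)Q_\la(v\bt;q,t)$ gives the probability measure
\begin{equation}\label{eq:measure}
\bM_{v,q,t}(\la)=\prod_{i,j\ge0}(1-vq^it^j)\cdot\frac{v^{|\la|}\,t^{2n(\la)}}{\prod_{\square\in\la}(1-q^{a(\square)}t^{l(\square)+1})(1-q^{a(\square)+1}t^{l(\square)})}.
\end{equation}
Here $|\la|=\sum\la_i$, $n(\la)=\sum(i-1)\la_i$, and $a(\square),l(\square)$ are the arm and leg lengths of a box. This measure appears in work of Fulman \cite{Ful}, and is a \emph{Macdonald measure} in the sense of Borodin-Corwin \cite{BC}.

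\subsection{Hall-Littlewood polynomials and $p$-adic random matrices.}

Fix a prime $p$ and set $t=1/p$ for the rest of the paper. If $B$ is a nonsingular square matrix over a discrete valuation ring $S$ with uniformizer $p$, then $\coker(B)\cong\bigoplus_iS/p^{\la_i}S$ for a unique partition $\la$. We call the $\la_i$ the \emph{singular numbers} of $B$ and write $\SN(B)=\la$. Our sign convention is opposite to that of \cite{VP23}.

Friedman and Washington \cite{FW} showed that the singular numbers of a large Haar matrix over $\Z_p$ converge in law to $\bM_{t,0,t}$, the Cohen-Lenstra measure. Van Peski \cite{VP21,VP23} showed that products and corners of invariant $p$-adic matrices are likewise described by Hall-Littlewood polynomials, and used this to compute Lyapunov exponents and to give a new proof of the classification of ergodic measures on infinite matrices. The limit laws for one matrix and for products are universal, by work of Wood \cite{Woo} and Nguyen-Van Peski \cite{NVP}. See \cite{Lvo} for quantitative versions.

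All of these results have $q=0$. On the combinatorial side there is no such restriction: the boundary theorem of \cite{VP23} has two-parameter counterparts due to Cuenca \cite{Cue} and Olshanski \cite{Ols}. This raises the question of whether the second Macdonald parameter has any meaning for $p$-adic random matrices. We show that it does.

\subsection{Twisted products and Macdonald measures.}

Let $z$ be an indeterminate and $R=\Z_p[z]_{(p)}$, a discrete valuation ring with uniformizer $p$ and residue field $\F_p(z)$. The valuation of a polynomial is the least valuation of its coefficients. Given $n\times n$ matrices $A_0,A_1,\ldots$ over $\Z_p$, their \emph{twisted product} is
\begin{equation}\label{eq:twisted}
B_L(z)=A_0DA_1D\cdots DA_{L-1},\qquad D=\diag(\underbrace{1,\ldots,1}_{\lfloor n/2\rfloor},\underbrace{z,\ldots,z}_{\lceil n/2\rceil}).
\end{equation}
We take its singular numbers over $R$. One may think of $z$ as a generic unit in a large unramified extension of $\Z_p$. Note that $D\in\GL_n(R)$, and that $B_L(1)$ is the ordinary product.

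\begin{defi}
A random matrix over $\Z_p$ is \emph{$\alpha$-balanced} if its entries are independent and each lies in any given residue class mod $p$ with probability at most $1-\alpha$. It is \emph{$\alpha$-balanced with weight $w\ge0$} if its law is that of an $\alpha$-balanced matrix multiplied by $|\det|_p^w$ and normalized.
\end{defi}

Define coefficients $K_{\la\ka}=K_{\la\ka}(q,t)$ by expanding Macdonald polynomials in Hall-Littlewood polynomials:
\begin{equation}\label{eq:K}
\frac{P_\la(\bx;q,t)}{P_\la(\bt;q,t)}=\sum_\ka K_{\la\ka}\,\frac{P_\ka(\bx;0,t)}{P_\ka(\bt;0,t)}.
\end{equation}
Our first main result is the following.

\begin{thm}\label{thm:main}
Fix $\alpha>0$, $u\ge0$ and $s>0$, and set $q=p^{-s}$, $v=p^{-1-u}$. For each $n$ let $A_0,A_1,\ldots$ be independent $n\times n$ matrices, with $A_d$ being $\alpha$-balanced with weight $u+sd$. Let $L=L(n)\to\infty$ at any rate. Then for every partition $\la$,
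\[
\lim_{n\to\infty}\Pr\big(\SN(B_L(z))=\la\big)=\bM_{v,q,t}(\la).
\]
More generally, if $z_1,\ldots,z_m\in\Z_p^\times$ are distinct mod $p$, then for all $\la,\ka^{(1)},\ldots,\ka^{(m)}$,
\[
\lim_{n\to\infty}\Pr\big(\SN(B_L(z))=\la,\ \SN(B_L(z_i))=\ka^{(i)}\text{ for all }i\big)=\bM_{v,q,t}(\la)\prod_{i=1}^mK_{\la\ka^{(i)}}.
\]
\end{thm}

With the same weights, the ordinary product $B_L(1)$ gives a Hall-Littlewood measure in which $q$ only enters the specialization. It is the twist that turns $q$ into the Macdonald parameter. The second statement says that, given $\la$, the specializations at different residue classes are independent, and that the transition matrix from Macdonald to Hall-Littlewood polynomials is their conditional law.

The case $u=0$, $s=1$ has $v=q=t$, and is a Schur measure. By \cite{OR} it can be described as follows.

\begin{cor}
If $A_d$ has weight $d$, then $\SN(B_L(z))$ converges in law to the main diagonal of a random plane partition $\pi$ with $\Pr(\pi)\propto p^{-|\pi|}$. In particular the limiting particles $\la_i-i$ form a determinantal point process.
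\end{cor}

\begin{rmk}
For $p$ odd, take $m=2$ and reweight the limit law by
\[
\frac{P_{\ka^{(1)}}(\bx;0,t)\,P_{\ka^{(2)}}(\by;0,t)}{P_{\ka^{(1)}}(\bt;0,t)\,P_{\ka^{(2)}}(\bt;0,t)},
\]
where $\bx,\by$ are finite lists of numbers in $[0,1]$. By \eqref{eq:K}, $\la$ then follows the general Macdonald measure, proportional to $P_\la(\bx;q,t)Q_\la(v\by;q,t)$. We stress that our results concern Macdonald measures only. We do not obtain multi-level Macdonald processes, nor a matrix model for the two-parameter cotransition probabilities of \cite{Cue,Ols}.
\end{rmk}

\subsection{Lyapunov exponents.}

Now let the $A_d$ be identically distributed. The singular numbers then grow linearly in $L$. For the ordinary product of Haar matrices the $j$th growth rate is $1/(p^j-1)$, see \cite{VP21}. The twisted product is not invariant under $\GL_n(R)$, so the method of \cite{VP21} does not apply to it. Nonetheless Theorem \ref{thm:main}, in the limit $q\to1$, determines its growth rates in large dimension.

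Let $(a;t)_r=\prod_{i=0}^{r-1}(1-at^i)$ and
\begin{equation}\label{eq:bessel}
J(\zeta,v)=\sum_{r\ge0}\frac{(-1)^rt^{\binom r2}\zeta^r}{(t;t)_r(v;t)_r}.
\end{equation}
Up to a prefactor and a change of variable this is the Hahn-Exton $q$-Bessel function. For $0<v\le t$ its zeros $\zeta_1(v)<\zeta_2(v)<\cdots$ are positive and simple. This is known \cite{KS}, and also follows from our proof. Set
\[
\gamma_j(v)=-v\frac{d}{dv}\log\zeta_j(v).
\]

\begin{thm}\label{thm:lyapunov}
Fix $u\ge0$ and $j\ge1$, and let $v=p^{-1-u}$.
\begin{enumerate}
\item Let the $A_d$ be iid $n\times n$ matrices with density proportional to $|\det|_p^u$ with respect to additive Haar measure. Then $\SN(B_L(z))_j/L$ converges almost surely to a constant $\gamma_j^{(n)}$ as $L\to\infty$, and $\lim_{n\to\infty}\gamma_j^{(n)}=\gamma_j(v)$.
\item Let the $A_d$ be independent and $\alpha$-balanced with weight $u$. For fixed $L$, $\SN(B_L(z))$ converges in law as $n\to\infty$ to a random partition $\la(L)$, whose law depends only on $p,u,L$. Moreover $\la(L)_j/L\to\gamma_j(v)$ in probability as $L\to\infty$.
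\end{enumerate}
\end{thm}

For example, for Haar matrices over $\Z_2$ the twist changes the first two exponents from $1$ and $1/3$ to approximately $1.32$ and $0.26$.

\subsection{Proof methods and sheaves on the projective line.}

We attach to a twisted product a graded module over $\Z_p[x,y]$. For large $n$ this module behaves like a random coherent sheaf on $\bP^1_{\Z_p}$, supported on the special fiber and chosen with probability inversely proportional to its number of automorphisms. We prove this by the moment method, following \cite{Woo,NVP,SW}. The singular numbers over $R$ record the sheaf at the generic point of the special fiber, and the weights in Theorem \ref{thm:main} become $q$ raised to its degree.

It then remains to count these sheaves. With $\F_p[[\theta]]$ in place of $\Z_p$ they are vector bundles on $\bP^1_{\F_p}$ with a nilpotent endomorphism, and the count is a theorem of Mellit \cite{Mel}, building on Schiffmann \cite{Sch} and Mozgovoy-Schiffmann \cite{MS}. Theorem \ref{thm:count} below is the version over $\Z_p$. We give a self-contained proof, but its plan is Mellit's: show that different fibers are conditionally independent, then identify the Macdonald polynomials by orthogonalization. The chains of subsheaves in that proof come from \cite{Sch}. The new ingredients here are the twisted product, its relation to these sheaves, and the argument for the Lyapunov exponents.

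For the latter we show that sums of top singular numbers are additive up to a bounded error when two products are concatenated. As $q\to1$ the weights vary slowly, so the Macdonald measure concentrates at integrals of Lyapunov exponents. We compute these integrals with Macdonald difference operators, used as in \cite{BC}. A similar concentration in classical random matrix theory is studied in \cite{GM}.

\subsection{Outline.}

Section \ref{sec:prelim} collects facts on symmetric functions. In Section \ref{sec:sheaves} we count sheaves. In Section \ref{sec:universality} we prove universality and deduce Theorem \ref{thm:main}, and in Section \ref{sec:lyapunov} we prove Theorem \ref{thm:lyapunov}.

\section{Macdonald and Hall-Littlewood polynomials}\label{sec:prelim}

We write $\la'$ for the conjugate partition and $\le$ for dominance order on partitions of the same size. The following facts are in \cite[Chapter VI]{Mac}. The function $P_\la$ is the monomial symmetric function $m_\la$ plus a combination of the $m_\mu$ with $\mu<\la$, and $Q_\la$ is a positive multiple of $P_\la$. The Cauchy identity reads
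\begin{equation}\label{eq:cauchy}
\sum_\la P_\la(\bx;q,t)Q_\la(\by;q,t)=\Pi_{q,t}(\bx;\by):=\prod_{i,j}\frac{(tx_iy_j;q)_\infty}{(x_iy_j;q)_\infty}=\prod_{d\ge0}\Pi_{0,t}(q^d\bx;\by).
\end{equation}
In particular $\Pi_{q,t}(\bx;v\bt)=\prod_i(vx_i;q)_\infty^{-1}$. Together with the principal specialization formula this gives $\bM_{v,q,t}(\la)=P_\la(\bt)Q_\la(v\bt)/\Pi_{q,t}(\bt;v\bt)$.

A finite abelian $p$-group $G\cong\bigoplus\Z/p^{\ka_i}\Z$ has \emph{type} $\ka$. We write
\[
\varphi_G(\bx)=\varphi_\ka(\bx)=P_\ka(\bx;0,t)/P_\ka(\bt;0,t).
\]
By \cite[II (1.6)]{Mac}, $|\Aut G|^{-1}=t^{|\ka|}P_\ka(\bt;0,t)Q_\ka(\bt;0,t)$. Hence \eqref{eq:cauchy} at $q=0$ becomes
\begin{equation}\label{eq:hlcauchy}
\sum_G\frac{\varphi_G(\bx)\varphi_G(\by)}{|\Aut G|}=\Pi_{0,t}(t\bx;\by).
\end{equation}
Throughout, sums over groups or sheaves are over isomorphism classes.

We will use Riedtmann's formula. For finite abelian $p$-groups, the proportion of classes in $\Ext^1(G,G')$ with middle term $H$ is $g^H_{G,G'}|\Aut G||\Aut G'|/|\Aut H|$, where $g^H_{G,G'}$ is the Hall number. Combined with the relation between Hall numbers and Hall-Littlewood structure constants \cite[III \S3]{Mac}, it says that the middle term $H$ of a uniformly random class satisfies
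\begin{equation}\label{eq:hall}
\E\,\varphi_H=\varphi_G\varphi_{G'}.
\end{equation}

Two standard facts about an $n\times n$ additive Haar matrix $A$ over $\Z_p$ will be needed. First, by \cite{FW},
\begin{equation}\label{eq:fw}
\lim_{n\to\infty}\Pr(\coker A\cong G)=(t;t)_\infty/|\Aut G|.
\end{equation}
Second, $\E|\det A|_p^w=(t;t)_n/(t^{1+w};t)_n$. So after weighting by $|\det A|_p^w$, the variable $\val\det A$ is a sum of independent geometric variables with ratios $v,vt,\ldots,vt^{n-1}$, where $v=t^{1+w}$.

\begin{lem}\label{lem:operator}
Let $v<q$, and let $e_r$ be the $r$th elementary symmetric function. If $\la$ has law $\bM_{v,q,t}$, then
\[
\E\,e_r\big(q^{-\la_1},q^{-\la_2}t,q^{-\la_3}t^2,\ldots\big)=\frac{t^{\binom r2}}{(t;t)_r\,(v/q;t)_r}.
\]
\end{lem}

\begin{proof}
Work in $N$ variables, and let $T_I$ multiply $x_i$ by $q^{-1}$ for $i\in I$. Since $P_\la(\bx;q,t)=P_\la(\bx;q^{-1},t^{-1})$, the Macdonald operator
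\[
t^{-\binom r2}\sum_{|I|=r}\ \prod_{i\in I,\,k\notin I}\frac{t^{-1}x_i-x_k}{x_i-x_k}\ T_I
\]
acts on $P_\la$ with eigenvalue $e_r(q^{-\la_1}t^{1-N},\ldots,q^{-\la_N})$, see \cite[VI \S\S3--4]{Mac}. At $\bx=(1,t,\ldots,t^{N-1})$ only $I=\{1,\ldots,r\}$ contributes. Its coefficient is $e_r(t^{1-N},\ldots,1)$, as one sees by applying the operator to $1$. At this point $T_I$ multiplies $\Pi_{q,t}(\bx;v\bt)$ by $(v/q;t)_r^{-1}$.

Apply the operator to \eqref{eq:cauchy} with $\by=v\bt$, multiply by $t^{r(N-1)}$, and let $N\to\infty$ using monotone convergence. Since $e_r(\bt)=t^{\binom r2}/(t;t)_r$, the result follows.
\end{proof}

\section{Sheaves on the $p$-adic projective line}\label{sec:sheaves}

Let $\bP=\bP^1_{\Z_p}$, with homogeneous coordinates $x,y$ and $z=x/y$. Let $C=\bP^1_{\F_p}$ be its special fiber. The local ring of $\bP$ at the generic point of $C$ is $R$. We write $M[p^i]$ for the kernel of $p^i$ on a sheaf $M$.

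\subsection{Types, fibers and layers.}

\begin{defi}
$\cV$ is the category of coherent sheaves on $\bP$ which are killed by a power of $p$ and have no nonzero subsheaf of finite length. The stalk of $M\in\cV$ at the generic point of $C$ is isomorphic to $\bigoplus R/p^{\la_i}R$ for a partition $\la=\la(M)$, the \emph{generic type} of $M$. For a section $\sigma\in\bP(\Z_p)$, the \emph{fiber} $M_\sigma=\sigma^*M$ is a finite abelian $p$-group, whose type we denote by $\ka_\sigma(M)$.
\end{defi}

The class $\cV$ is closed under subsheaves and extensions. Multiplication by $p^{i-1}$ embeds $M[p^i]/M[p^{i-1}]$ in $M[p]$, so this quotient is a vector bundle on $C$, of rank $\la_i'$. Thus $M$ is an iterated extension of $|\la|$ line bundles on $C$. We let $\deg M$ be the sum of their degrees.

\begin{lem}\label{lem:dominance}
The functor $M\mapsto M_\sigma$ preserves short exact sequences in $\cV$, and $\ka_\sigma(M)\le\la(M)$.
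\end{lem}

\begin{proof}
A local equation of $\sigma$ acts injectively on $M$, because its kernel has finite length. This gives exactness, and hence $|\ka_\sigma|=|\la|$. The quotient of $M/p^jM$ by its largest subsheaf of finite length lies in $\cV$. Its fiber has length $\la_1'+\cdots+\la_j'$ and is a quotient of $M_\sigma/p^jM_\sigma$. Hence $\ka_\sigma'\ge\la'$.
\end{proof}

\begin{lem}\label{lem:layers}
Each $M\in\cV$ has a unique finite filtration $\cdots\subset M_{\ge d+1}\subset M_{\ge d}\subset\cdots$, running from $0$ to $M$, with $M_{\ge d}/M_{\ge d+1}\cong G_d\otimes\cO(d)$ for finite abelian $p$-groups $G_d$.
\end{lem}

\begin{proof}
For large $d$ we have $H^0(M(-d-1))=0$. We claim that whenever this holds, the evaluation map $G\otimes\cO(d)\to M$ with $G=H^0(M(-d))$ is injective, and its cokernel $M'$ lies in $\cV$ and has $H^0(M'(-d))=0$.

We induct on $|G|$. An element of order $p$ in $G$ gives an injection $\cO_C(d)\to M[p]$. Its image is a subbundle, since otherwise its saturation would have degree greater than $d$. Hence $M_1=M/\cO_C(d)$ lies in $\cV$. As $H^1(\cO_C)=H^1(\cO_C(-1))=0$, we have $H^0(M_1(-d-1))=0$ and $H^0(M_1(-d))=G/(\Z/p\Z)$. The claim for $M_1$ now gives the claim for $M$.

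Repeating the claim with $(M',d-1)$ in place of $(M,d)$ produces the filtration. It is unique because, in any such filtration, the first nonzero step is the image of the evaluation map.
\end{proof}

We call the groups $G_d=G_d(M)$ the \emph{layers} of $M$. Clearly $\deg M=\sum_dd\log_p|G_d|$. Let $\cV^+$ consist of the sheaves with $G_d=0$ for $d<0$, and $\cV^-$ of those with $G_d=0$ for $d>0$. Then
\begin{equation}\label{eq:negative}
M\in\cV^-\iff H^0(M(-1))=0\iff H^0(M[p](-1))=0.
\end{equation}

Being an iterated extension of line bundles on $C$, each $M\in\cV$ is locally the cokernel of an injective square matrix. The sheaf $M^\vee=\mathcal Ext^1(M,\cO)$ is locally the cokernel of the transposed matrix. So $M\mapsto M^\vee$ is an exact involutive anti-equivalence of $\cV$, which preserves $\la$, $\ka_\sigma$ and $|\Aut|$. It reverses the order of the layers, negates the degree, and exchanges $\cV^+$ with $\cV^-$.

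The goal of this section is the following count.

\begin{thm}\label{thm:count}
Let $0<q<1$ and let $\sigma_1,\ldots,\sigma_m\in\bP(\Z_p)$ be distinct mod $p$. Then
\[
\sum_{\substack{M\in\cV^+:\ \la(M)=\la,\\ \ka_{\sigma_i}(M)=\ka^{(i)}\text{ for all }i}}\frac{q^{\deg M}}{|\Aut M|}=t^{|\la|}P_\la(\bt;q,t)Q_\la(\bt;q,t)\prod_{i=1}^mK_{\la\ka^{(i)}}.
\]
\end{thm}

\subsection{The joint law of two fibers.}

Given groups $G_0,G_1,\ldots$, almost all trivial, build a random sheaf from the highest degree downward. At step $d$, having built $X_{\ge d+1}$, let $X_{\ge d}$ be the middle term of a uniformly random class in $\Ext^1(G_d\otimes\cO(d),X_{\ge d+1})$. Call $X=X_{\ge0}$ the \emph{random gluing} of the $G_d$.

\begin{lem}\label{lem:gluing}
If $M$ has layers $G_d$, then $\Pr(X\cong M)=\prod_d|\Aut G_d|/|\Aut M|$. If $\sigma,\tau\in\bP(\Z_p)$ are distinct mod $p$, then
\[
\E\big[\varphi_{X_\sigma}(\bx)\varphi_{X_\tau}(\by)\big]=\prod_d\varphi_{G_d}(\bx)\varphi_{G_d}(\by).
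\]
\end{lem}

\begin{proof}
It suffices to analyze one step, say the last. Put $G=G_0$, $X'=X_{\ge1}$, $V=H^0(X')$, and present $G$ as the cokernel of a square matrix $A$ of size $n$. Since $H^1(X')=0$, we have
\begin{equation}\label{eq:ext}
\Hom(G\otimes\cO,X')=\ker(A|V^n),\qquad\Ext^1(G\otimes\cO,X')=\coker(A|V^n)=\Ext^1(G,V).
\end{equation}
These groups have the same order, as $V$ is finite.

By the uniqueness in Lemma \ref{lem:layers}, the classes with a given middle term $M$ form one orbit under $\Aut G\times\Aut X'$. The stabilizer is the quotient of $\Aut M$ by $\Hom(G\otimes\cO,X')$. So this orbit has probability $|\Aut G||\Aut X'|/|\Aut M|$, and the first statement follows by induction.

All layers of $X'$ have degree at least $1$, so $H^1(X'(-2))=0$. Hence $V\to X'_\sigma\oplus X'_\tau$ is surjective. By \eqref{eq:ext}, the induced classes in $\Ext^1(G,X'_\sigma)$ and $\Ext^1(G,X'_\tau)$ are independent and uniform. The second statement follows from \eqref{eq:hall} and induction.
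\end{proof}

Summing over the layers, and using \eqref{eq:hlcauchy} and \eqref{eq:cauchy}, we obtain
\begin{equation}\label{eq:twofibers}
\sum_{M\in\cV^+}\frac{q^{\deg M}}{|\Aut M|}\,\varphi_{M_\sigma}(\bx)\varphi_{M_\tau}(\by)=\prod_{d\ge0}\Pi_{0,t}(tq^d\bx;\by)=\Pi_{q,t}(t\bx;\by).
\end{equation}
Taking $\bx=\by=\bt$ shows that the total mass is finite. In particular
\[
Z_\la:=\sum_{M\in\cV^+,\ \la(M)=\la}\frac{q^{\deg M}}{|\Aut M|}<\infty.
\]

\subsection{Conditional independence of fibers.}

\begin{prop}\label{prop:independence}
For each $\la$ there is a probability measure $\rho_\la$ on partitions with the following property. Choose $M\in\cV^+$ of generic type $\la$ with probability $q^{\deg M}/(Z_\la|\Aut M|)$, and let $\sigma_1,\ldots,\sigma_m$ be distinct mod $p$. Then the $\ka_{\sigma_i}(M)$ are independent, each with law $\rho_\la$.
\end{prop}

\begin{proof}
By duality we may instead choose $M\in\cV^-$ with probability proportional to $q^{-\deg M}/|\Aut M|$. Let $c_i\in C$ be the reduction of $\sigma_i$. To $M$ we attach the chain of sheaves on $C$
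\[
F_1\supset F_2\supset\cdots\supset F_{\la_1},\qquad F_k=p^{k-1}M[p^k].
\]
Here $F_k$ is a vector bundle of rank $r_k=\la_k'$, and $\deg M=\sum_k\deg F_k$. By \eqref{eq:negative}, the condition $M\in\cV^-$ involves only $F_1$. We first describe $M$ given the chain, and then the chain itself.

\emph{Step 1: extensions.} Let $M'\in\cV$ and let $F$ be a vector bundle on $C$. Since $\Ext^2_C=0$, the change of rings spectral sequence gives an exact sequence
\begin{equation}\label{eq:change}
0\to\Ext^1_C(M'/pM',F)\to\Ext^1_\bP(M',F)\xrightarrow{\ \partial\ }\Hom_C(M'[p],F)\to0.
\end{equation}
The map $\partial$ sends an extension $0\to F\to M\to M'\to0$ to the connecting homomorphism for multiplication by $p$. Thus $M[p]=F$ exactly when this homomorphism is injective. The same sequence holds for stalks at closed points, compatibly with localization.

For coherent sheaves $F',F$ on $C$ of ranks $r',r$, the Riemann-Roch theorem gives
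\[
\chi(F',F):=\dim\Hom_C(F',F)-\dim\Ext^1_C(F',F)=rr'+r'\deg F-r\deg F'.
\]
The sheaves $M'/pM'$ and $M'[p]$ are the cokernel and kernel of an endomorphism of $M'$, so they have the same rank and degree. Also $\Hom_\bP(M',F)=\Hom_C(M'/pM',F)$. Hence every fiber of $\partial$ has cardinality
\begin{equation}\label{eq:euler}
t^{\chi(M'[p],F)}\,|\Hom_\bP(M',F)|.
\end{equation}

\emph{Step 2: the law of the chain.} Fix $F_1$, and consider pairs $(M,\iota)$ with $\iota:M[p]\cong F_1$, each weighted by $1/|\Aut(M,\iota)|$. Giving such a pair amounts to giving three things:
\begin{itemize}
\item a subsheaf $F_2\subset F_1$;
\item a pair $(M',\iota')$ with $\iota':M'[p]\cong F_2$, where $M'=M/M[p]$;
\item an extension of $M'$ by $F_1$ whose image under $\partial$ is the inclusion $F_2\subset F_1$.
\end{itemize}
The automorphism group of an extension is $\Hom_\bP(M',F_1)$. So by \eqref{eq:euler} the third item contributes total weight $t^{\chi(F_2,F_1)}$, regardless of $M'$.

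Iterating, we find that our random $M$ can be sampled as follows. Choose $F_1$. Given $F_1$, choose subsheaves $F_1\supset F_2\supset\cdots$ of ranks $r_k$ with probability proportional to
\begin{equation}\label{eq:chainweight}
\prod_kq^{-\deg F_k}\,t^{\chi(F_{k+1},F_k)}.
\end{equation}
Finally put $M^{(\la_1)}=F_{\la_1}$, and let $M^{(k)}$ be a uniformly random extension of $M^{(k+1)}$ by $F_k$ among those which $\partial$ maps to the inclusion $F_{k+1}\subset F_k$. Then $M=M^{(1)}$.

\emph{Step 3: the stalks of the chain are independent.} Condition on $F_1$ and on the saturations $\bar F_k$ of $F_k$ in $F_1$. Choosing the chain then means choosing, at each closed point $c$ of $C$, nested submodules $F_{k,c}\subset\bar F_{k,c}$ of finite index, with equality at all but finitely many $c$. The weight \eqref{eq:chainweight} is the exponential of an affine function of the degrees, whose linear part depends only on $\la,q,p$, and
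\[
\deg F_k=\deg\bar F_k-\sum_c\dim_{\F_p}\bar F_{k,c}/F_{k,c}.
\]
So the weight is a product over $c$, and the local chains at $c_1,\ldots,c_m$ are independent. Over a discrete valuation ring, all flags of direct summands with given ranks in a free module are isomorphic. Hence the law of the isomorphism class of each local chain does not depend on $F_1$ or the $\bar F_k$.

\emph{Step 4: the stalks of $M$ are independent.} Condition on the chain and on $M^{(k+1)}$. The class of $M^{(k)}$ is uniform in a coset of $\Ext^1_C(M^{(k+1)}/p,F_k)$. Because $C$ is a curve, this group surjects onto the global sections of the finite length sheaf $\mathcal Ext^1_C(M^{(k+1)}/p,F_k)$, which are the direct sum of its stalks. Therefore the localized classes at $c_1,\ldots,c_m$ are independent, and each is uniform in the corresponding fiber of the local map $\partial$.

By downward induction on $k$, the stalks $M_{c_i}$ are conditionally independent given the chain, and each is produced from its local chain by the same local procedure. With Step 3, this shows that the stalks are independent, with laws that do not depend on the other chosen points. The fiber $M_{\sigma_i}$ is a function of the stalk at $c_i$. Its law is the same for all sections, because $\mathrm{PGL}_2(\Z_p)$ acts transitively on $\bP(\Z_p)$ and preserves the measure.
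\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
Let $h_\la=\sum_\ka\rho_\la(\ka)\varphi_\ka$. By Proposition \ref{prop:independence} with $m=2$, together with \eqref{eq:twofibers} and \eqref{eq:cauchy}, for each $r$ we have
\begin{equation}\label{eq:cholesky}
\sum_{|\la|=r}Z_\la h_\la(\bx)h_\la(\by)=t^r\sum_{|\mu|=r}P_\mu(\bx;q,t)Q_\mu(\by;q,t).
\end{equation}
By Lemma \ref{lem:dominance}, $h_\la=\sum_{\mu\le\la}c_{\la\mu}P_\mu(\cdot\,;q,t)$ for a triangular matrix $c$. Equation \eqref{eq:cholesky} says that $c^T\diag(Z)\,c$ is an invertible diagonal matrix $N$. So $c$ and $\diag(Z)$ are invertible, and $\diag(Z)\,c=(c^T)^{-1}N$ is both upper and lower triangular. Hence $c$ is diagonal.

Since $h_\la(\bt)=1$, we get $h_\la=P_\la(\cdot\,;q,t)/P_\la(\bt;q,t)$, that is, $\rho_\la(\ka)=K_{\la\ka}$. Comparing the terms of \eqref{eq:cholesky} then gives $Z_\la=t^{|\la|}P_\la(\bt)Q_\la(\bt)$.
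\end{proof}

\section{Universality for twisted products}\label{sec:universality}

Fix $L$. By Lemma \ref{lem:gluing} and \eqref{eq:fw},
\[
\mu_L(M)=(t;t)_\infty^L/|\Aut M|
\]
is a probability measure on the sheaves $M\in\cV$ whose layers vanish outside $0\le d<L$. It is the law of the random gluing of $L$ independent Cohen-Lenstra groups. The main step toward Theorem \ref{thm:main} is the following unweighted statement.

\begin{prop}\label{prop:universal}
For each $n$ let $A_0,\ldots,A_{L-1}$ be independent $\alpha$-balanced $n\times n$ matrices. Let $z_1,\ldots,z_m\in\Z_p^\times$, viewed also as sections of $\bP$, and let $X$ have law $\mu_L$. Then as $n\to\infty$,
\[
\Big(\SN(B_L(z)),\ \big(\SN(B_L(z_i))\big)_i,\ (\coker A_d)_d\Big)\longrightarrow\Big(\la(X),\ \big(\ka_{z_i}(X)\big)_i,\ (G_d(X))_d\Big)
\]
in law. In particular, $B_L(z)$ is nonsingular with probability tending to $1$.
\end{prop}

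\subsection{Graded modules.}

In this section a \emph{graded module} is a tuple $W=(W_0,\ldots,W_{L-1})$ of $\Z_p$-modules with linear maps $x,y:W_d\to W_{d-1}$ satisfying $xy=yx$. The graded modules killed by $p^e$ are the modules over a certain finite ring.

For a $\Z_p$-algebra $S$ and $\xi\in S$, let $W(\xi)$ be the quotient of $\bigoplus_dW_d\otimes S$ by the relations $xw=\xi w$ and $yw=w$, for $w\in W_d$, $d\ge1$. If $W$ is given by generators and relations, then $W(\xi)$ is given by the same ones with $x=\xi$ and $y=1$. Also put $G_d(W)=W_d/(xW_{d+1}+yW_{d+1})$, with $W_L=0$.

We compare two random graded modules. Each is generated by row vectors $\mathbf e_d$ of $n$ elements of $W_d$, for $0\le d<L$.

The first, $W^{\mathrm{prod}}$, has relations
\[
\mathbf e_dA_d=\mathbf e_{d+1}\Delta,\qquad\Delta=\diag(\underbrace{x,\ldots,x}_{\lfloor n/2\rfloor},\underbrace{y,\ldots,y}_{\lceil n/2\rceil}),\qquad\mathbf e_L=0.
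\]
If $\xi$ is a unit, then at $x=\xi$, $y=1$ these relations read $\mathbf e_{d+1}=\xi^{-1}\mathbf e_dA_dD(\xi)$. Eliminating $\mathbf e_1,\ldots,\mathbf e_{L-1}$ gives
\begin{equation}\label{eq:prodmodule}
W^{\mathrm{prod}}(\xi)\cong\coker B_L(\xi),\qquad G_d(W^{\mathrm{prod}})\cong\coker A_d.
\end{equation}
This applies to $\xi=z\in R$ and to $\xi=z_i\in\Z_p$.

The second, $W^{\mathrm{Haar}}$, has relations $\sum_{d'\ge d}\mathbf e_{d'}\cA_{d'd}=0$ for each $d$. Here $\cA_{d'd}$ is an $n\times n$ matrix of forms of degree $d'-d$ in $x,y$, and all coefficients are independent and Haar distributed in $\Z_p$. The block matrix $\cA$ is also an endomorphism of the sheaf $\bigoplus_{d<L}\cO(d)^n$. Let $X_n$ be its cokernel. Then $W^{\mathrm{Haar}}(z)$ is the generic stalk of $X_n$, and $W^{\mathrm{Haar}}(z_i)$ is its fiber at $z_i$.

\begin{lem}\label{lem:haar}
Almost surely $X_n\in\cV$, with layers $G_d(W^{\mathrm{Haar}})=\coker\cA_{dd}$. The law of $X_n$ converges to $\mu_L$.
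\end{lem}

\begin{proof}
The matrix $\cA$ is block triangular, and its diagonal blocks are almost surely nonsingular. This gives the first statement.

Let $X'$ be the cokernel of the submatrix with indices $d\ge1$. The map $H^0(\bigoplus_{d\ge1}\cO(d)^n)\to H^0(X')$ is surjective, since the kernel of the map of sheaves has no $H^1$. So $\sum_{d\ge1}\mathbf e_d\cA_{d0}$ is uniform in $H^0(X')^n$. By \eqref{eq:ext}, $X_n$ is a uniformly random extension of $\coker\cA_{00}\otimes\cO$ by $X'$. Inductively, $X_n$ is the random gluing of its layers. Now apply Lemma \ref{lem:gluing} and \eqref{eq:fw}.
\end{proof}

\subsection{Moments.}

The next estimate is a form of Wood's argument with codes \cite{Woo}. Let $V$ be a finite abelian $p$-group and $f\in V^n$, and let $U\subset V$ be the subgroup generated by the entries of $f$. Call a character $\psi$ of $U$ \emph{sparse} if $\psi(f_i)\ne1$ for fewer than $\delta n$ indices $i$. Call $f$ \emph{good} if only the trivial character is sparse, and the first $\lfloor n/2\rfloor$ entries and the last $\lceil n/2\rceil$ entries each generate $U$.

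\begin{lem}\label{lem:codes}
If $\delta>0$ is small enough in terms of $\alpha$ and $V$, the following hold uniformly over $\alpha$-balanced $n\times n$ matrices $A$ as $n\to\infty$.
\begin{enumerate}
\item If $f$ is good and generates $U$, then $\Pr(fA=g)=(1+o(1))|U|^{-n}$ uniformly in $f$ and $g\in U^n$. There are $(1-o(1))|U|^n$ such $f$.
\item $\sum_{f\text{ not good}}\max_g\Pr(fA=g)=o(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $U'$ be the intersection of the kernels of the sparse characters, and let $a$ be a column of $A$. There is $c=c(\alpha,V)>0$ with $|\E\,\psi(f_i)^{a_i}|\le1-c$ whenever $\psi(f_i)\ne1$. Characters which are nontrivial on $U'$ are not sparse. So Fourier inversion gives, for $w\in U$,
\[
\Pr(fa=w)=|U'|^{-1}\Pr(fa\in w+U')+O\big((1-c)^{\delta n}\big).
\]
If $U'=U$, multiplying over the $n$ columns gives the estimate in (1). For $\delta<1/4$, a uniform element of $U^n$ is good and generates $U$ with probability $1-o(1)$. This proves (1), and shows that the $f$ with $U'=U$ contribute $o(1)$ to (2).

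Suppose $U'\ne U$, so some $f_i\notin U'$. Given the other entries of $a$, the event $fa\in w+U'$ determines $a_i$ mod $p$. Hence
\[
\max_g\Pr(fA=g)\le(1+o(1))(1-\alpha)^n|U'|^{-n}.
\]
All but at most $|V|\delta n$ entries of $f$ lie in $U'$. For small $\delta$, the number of such $f$ with a given $U'$ is at most $|U'|^n(1-\alpha)^{-n/2}$. Summing over $U'$ proves (2).
\end{proof}

\begin{lem}\label{lem:moments}
For each finite graded module $W$, both $\E|\Sur(W^{\mathrm{prod}},W)|$ and $\E|\Sur(W^{\mathrm{Haar}},W)|$ tend to $1$.
\end{lem}

\begin{proof}
A homomorphism from either module to $W$ is given by the images $f_d\in W_d^n$ of the generators. There are $\prod_d|W_d|^n$ tuples $(f_d)$, and a proportion $1-o(1)$ of them generate $W$. For $W^{\mathrm{Haar}}$, the relations evaluated at a generating tuple are independent and uniform, so they all vanish with probability $\prod_d|W_d|^{-n}$. This proves the second limit.

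For the first, write
\[
\E|\Hom(W^{\mathrm{prod}},W)|=\sum_{(f_d)}\prod_{d}\Pr(f_dA_d=f_{d+1}\Delta),\qquad f_L=0.
\]
By Lemma \ref{lem:codes}, $\sum_{f_d}\max_g\Pr(f_dA_d=g)$ is bounded, and is $o(1)$ when restricted to $f_d$ that are not good. So tuples in which some $f_d$ is not good contribute $o(1)$.

Suppose all $f_d$ are good, and let $f_d$ generate $U_d$. The entries of $f_{d+1}\Delta$ generate $xU_{d+1}+yU_{d+1}$. Hence the product vanishes unless $(U_d)$ is a graded submodule of $W$. By Lemma \ref{lem:codes}(1), each graded submodule contributes $1+o(1)$. Thus $\E|\Hom(W^{\mathrm{prod}},W)|$ tends to the number of graded submodules of $W$. Since $|\Hom(\cdot,W)|=\sum_{U\subset W}|\Sur(\cdot,U)|$, the first limit follows by induction on $|W|$.
\end{proof}

The following is a special case of the results of Sawin and Wood \cite{SW}. We include the short proof.

\begin{lem}\label{lem:momentproblem}
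Let $Y_n$ be random finite modules over a finite ring, with $\E|\Sur(Y_n,W)|\to1$ for every finite module $W$. Then $Y_n$ converges in law, and the limit depends only on the ring.
\end{lem}

\begin{proof}
There are finitely many simple modules $S_i$, and $\E|\Hom(Y_n,S_i)|$ is bounded. So the number of generators of $Y_n$ is tight, and hence so is $Y_n$. Let $Y$ be a subsequential limit. Since $|\Hom(Y_n,W)|^2=|\Hom(Y_n,W\oplus W)|$ has bounded mean, $\E|\Sur(Y,W)|=1$ for all $W$. It remains to see that this determines the law of $Y$.

A surjection $Y\to W$ is an isomorphism exactly when its kernel $N$ vanishes. We expand this condition using the M\"obius function of the lattice of submodules of $N$. That function is supported on the submodules $N'$ with $S=N/N'$ semisimple. For $S=\bigoplus S_i^{r_i}$ it equals $\mathrm{mob}(S)=\prod_i(-1)^{r_i}k_i^{\binom{r_i}2}$, where $k_i=|\mathrm{End}\,S_i|$. Grouping terms by the extension $Y/N'$ of $W$ by $S$ gives
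\[
|\Aut W|\,\mathbf 1(Y\cong W)=\sum_{S\text{ semisimple}}\frac{\mathrm{mob}(S)}{|\Aut S||\Hom(W,S)|}\sum_{\eta\in\Ext^1(W,S)}|\Sur(Y,W_\eta)|,
\]
where $W_\eta$ is the middle term of $\eta$. The order of $\Ext^1(W,S)$ grows only exponentially in $\sum r_i$, while $|\Aut S|$ is at least a constant times $\prod k_i^{r_i^2}$. So we may take expectations term by term, and this determines $\Pr(Y\cong W)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:universal}]
By Lemmas \ref{lem:moments} and \ref{lem:momentproblem}, for each $e$ the reductions of $W^{\mathrm{prod}}$ and $W^{\mathrm{Haar}}$ mod $p^e$ have the same limit law. The reduction of $W$ mod $p^e$ determines the reductions of $W(z)$, $W(z_i)$ and $G_d(W)$. Now use \eqref{eq:prodmodule} and Lemma \ref{lem:haar}. The limit $X$ is killed by $p^{e-1}$ with probability tending to $1$ as $e\to\infty$, so the reduction can be removed.
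\end{proof}

\subsection{Proof of Theorem \ref{thm:main}.}

First keep $L$ fixed. The product of the weights is $\prod_d|\coker A_d|^{-u-sd}$. This is a bounded function of the data in Proposition \ref{prop:universal}, and its value on a sheaf $M$ is $t^{u|\la(M)|}q^{\deg M}$. So in the weighted model the singular numbers converge jointly to the generic type and fiber types of a sheaf $M$, whose layers vanish outside $0\le d<L$, chosen with probability proportional to
\[
t^{u|\la(M)|}q^{\deg M}/|\Aut M|.
\]
As $L\to\infty$ this converges in total variation to the measure on $\cV^+$ given by the same formula. By Theorem \ref{thm:count} and $v=t^{1+u}$, the resulting joint law is $\bM_{v,q,t}(\la)\prod_iK_{\la\ka^{(i)}}$.

It remains to allow $L$ to depend on $n$. By the case $L=1$ of Proposition \ref{prop:universal}, there is $n_0=n_0(\alpha,p)$ such that any $\alpha$-balanced matrix of size $n\ge n_0$ lies in $\GL_n(\Z_p)$ with probability at least $(t;t)_\infty/2$. Outside $\GL_n(\Z_p)$ the weight of $A_d$ is at most $q^d$. Hence
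\[
\Pr(A_d\notin\GL_n(\Z_p))\le2q^d/(t;t)_\infty.
\]
Multiplying on the right by invertible matrices does not change singular numbers. So for $L\ge L_0$, replacing $B_L$ by $B_{L_0}$ changes the singular numbers in the theorem with probability $O(q^{L_0})$, uniformly in $n\ge n_0$. Letting $n\to\infty$ and then $L_0\to\infty$ completes the proof. \qed

\medskip
The last bound also shows that for $n\ge n_0$ the sequence $\SN(B_L(z))$ is almost surely eventually constant in $L$. Theorem \ref{thm:main} holds for this eventual value as well.

\section{Lyapunov exponents of twisted products}\label{sec:lyapunov}

For a nonsingular matrix $B$ over $R$ with $\SN(B)=\la$, let $S_j(B)=S_j(\la)=\la_1+\cdots+\la_j$. This is minus the least valuation of a $j\times j$ minor of $B^{-1}$. Hence $S_j(B'B'')\le S_j(B')+S_j(B'')$. Also $S_j(B')\le S_j(B'B'')$, since $\coker B'$ is a quotient of $\coker(B'B'')$. Below, $C$ denotes constants depending only on $p$ and $j$, and $n\ge j$.

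\subsection{Approximate additivity.}

\begin{lem}\label{lem:additive}
Let $B',B''$ be nonsingular $n\times n$ matrices over $R$, and let $U$ be Haar distributed on $\GL_n(\Z_p)$. Then
\[
\E\big[S_j(B')+S_j(B'')-S_j(B'UB'')\big]\le C.
\]
\end{lem}

\begin{proof}
Write $B'=U_1\diag(p^{\la_i})V_1$ and $B''=U_2\diag(p^{\mu_i})V_2$ with $U_k,V_k\in\GL_n(R)$. Let $F(Y)$ be the upper left $j\times j$ minor of $U_2^{-1}YV_1^{-1}$. The upper left minor of $V_2(B'UB'')^{-1}U_1$ has valuation $\val F(U^{-1})-S_j(\la)-S_j(\mu)$. So the quantity in brackets is at most $\val F(U^{-1})$.

By the Cauchy-Binet formula, $F(Y)=\sum_{I,I'}a_Ib_{I'}\det Y_{I,I'}$, where some $a_I$ and some $b_{I'}$ are units of $R$. Thus $F$ is homogeneous of degree $j$, is affine in each entry of $Y$, and has a monomial with unit coefficient.

Let $Y$ be an additive Haar matrix over $\Z_p$, and condition on the entries outside that monomial. If $a,b\in R$, $a\ne0$, and $\xi$ is Haar in $\Z_p$, then $\Pr(\val(a\xi+b)\ge\val a+k)\le t^k$. Applying this to the $j$ remaining entries in turn gives $\E\val F(Y)\le jt/(1-t)$. Finally, $U^{-1}$ has the law of $Y$ conditioned to be invertible, an event of probability at least $(t;t)_\infty$.
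\end{proof}

Given $\bv=(v_0,\ldots,v_{\ell-1})\in[0,t]^\ell$, let the $A_d$ be independent additive Haar matrices with weights $w_d$, where $v_d=t^{1+w_d}$. When $v_d=0$ we take $A_d$ to be Haar on $\GL_n(\Z_p)$. Put
\[
f_j^{(n)}(\bv)=\E\,S_j(B_\ell(z)).
\]
We have $S_j(B_\ell(z))\le\sum_d\val\det A_d$. By Section \ref{sec:prelim}, the $d$th term has mean at most $Cv_d$ and second moment at most $C$. So by Proposition \ref{prop:universal}, $f_j^{(n)}(\bv)$ converges as $n\to\infty$ to
\[
f_j^{(\infty)}(\bv)=\sum_MS_j(\la(M))\,\frac{\prod_{d<\ell}(v_d;t)_\infty(v_d/t)^{\log_p|G_d(M)|}}{|\Aut M|},
\]
the sum being over the support of $\mu_\ell$. This function is continuous on $[0,t]^\ell$ by dominated convergence.

Each $A_d$ is invariant in law under left multiplication by $\GL_n(\Z_p)$. So Lemma \ref{lem:additive} applies whenever we cut a twisted product in two. For the concatenation $\bv\bv'$ and all $n\le\infty$ it gives
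\[
0\le f_j^{(n)}(\bv)+f_j^{(n)}(\bv')-f_j^{(n)}(\bv\bv')\le C.
\]
Write $v[\ell]$ for $v$ repeated $\ell$ times. It follows that $\Gamma_j^{(n)}(v)=\lim_\ell f_j^{(n)}(v[\ell])/\ell$ exists, and that
\begin{equation}\label{eq:uniform}
\big|\ell^{-1}f_j^{(n)}(v[\ell])-\Gamma_j^{(n)}(v)\big|\le C/\ell\qquad\text{for all }n\le\infty.
\end{equation}
Hence $\Gamma_j^{(n)}(v)\to\Gamma_j(v):=\Gamma_j^{(\infty)}(v)$. The function $\Gamma_j$ is continuous on $[0,t]$, and $0\le\Gamma_j(v)\le Cv$.

\begin{lem}\label{lem:slow}
Let $0<v\le t$, and let $\omega(\theta)$ be either $v\mathbf 1(\theta<1)$ or $ve^{-\theta}$, for $\theta\ge0$. Take $v_d=\omega(\eps d)$ for all $d\ge0$, and let $\la$ be the eventual value of $\SN(B_L(z))$. Then
\[
\lim_{\eps\to0}\ \limsup_{n\to\infty}\ \E\Big|\eps S_j(\la)-\int_0^\infty\Gamma_j(\omega(\theta))\,d\theta\Big|=0.
\]
\end{lem}

\begin{proof}
Fix $\ell\ge1$ and $T>0$, with $T=1$ in the first case. Split the first $\ell\lfloor T/(\eps\ell)\rfloor$ factors into blocks of length $\ell$. Let $\Sigma$ be the sum, over the blocks, of $S_j$ of the twisted product of that block.

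The remaining factors change $S_j$ by at most the sum of the valuations of their determinants. Each cut between blocks costs at most $C$ in expectation, by Lemma \ref{lem:additive}. Therefore
\[
\eps\,\E|S_j(\la)-\Sigma|\le C\Big(\frac T\ell+\eps\ell+\int_T^\infty\omega(\theta)\,d\theta\Big).
\]
The blocks are independent, so $\mathrm{Var}(\eps\Sigma)\le C\eps\ell T$. As $n\to\infty$ and then $\eps\to0$, the mean of $\eps\Sigma$ tends to $\int_0^T\ell^{-1}f_j^{(\infty)}(\omega(\theta)[\ell])\,d\theta$, by continuity of $f_j^{(\infty)}$. By \eqref{eq:uniform} this is within $CT/\ell$ of $\int_0^T\Gamma_j(\omega(\theta))\,d\theta$. Now let $\ell\to\infty$ and, in the second case, $T\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lyapunov}.}

Put $\Gamma_0=0$ and $\tilde\gamma_j=\Gamma_j-\Gamma_{j-1}$. In the setting of (1), the subadditive ergodic theorem gives $S_j(B_L(z))/L\to\Gamma_j^{(n)}(v)$ almost surely. So $\gamma_j^{(n)}$ exists and tends to $\tilde\gamma_j(v)$. In the setting of (2), Proposition \ref{prop:universal} shows that $\la(L)$ exists and has the same law as for Haar entries. The first case of Lemma \ref{lem:slow}, with $\eps=1/L$, gives $\la(L)_j/L\to\tilde\gamma_j(v)$ in probability. It remains to show that $\tilde\gamma_j=\gamma_j$.

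Take the second case of Lemma \ref{lem:slow} and put $q=e^{-\eps}$. By Theorem \ref{thm:main}, the $n\to\infty$ limit of $\la$ has law $\bM_{v,q,t}$. Hence under this measure, as $q\to1$,
\[
\eps\la_j\longrightarrow\Lambda_j(v):=\int_0^v\tilde\gamma_j(w)\,\frac{dw}w\qquad\text{in probability.}
\]
Thus $q^{-\la_j}t^{j-1}\to\xi_j:=e^{\Lambda_j(v)}t^{j-1}$ in probability. Since $\la_j$ is weakly decreasing in $j$, the $\xi_j$ are positive and strictly decreasing, with $\xi_j\le t^{j-1}\xi_1$.

Let $Y_r=e_r(q^{-\la_1},q^{-\la_2}t,\ldots)$. The bound $q^{-\la_j}t^{j-1}\le q^{-\la_1}t^{j-1}$ controls the tail of the variables, so $Y_r\to e_r(\xi_1,\xi_2,\ldots)$ in probability. Also $Y_r\le q^{-r|\la|}e_r(\bt)$. By \eqref{eq:measure},
\[
\E\,q^{-2r|\la|}=\prod_{i=1}^{2r}(vq^{-i};t)_\infty^{-1},
\]
which stays bounded as $q\to1$. So $Y_r$ is uniformly integrable, and Lemma \ref{lem:operator} yields
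\[
e_r(\xi_1,\xi_2,\ldots)=\frac{t^{\binom r2}}{(t;t)_r(v;t)_r}\qquad\text{for all }r.
\]

Comparing with \eqref{eq:bessel}, we get $J(\zeta,v)=\prod_j(1-\xi_j\zeta)$. Hence the zeros of $J(\cdot,v)$ are positive and simple, and
\[
\log\zeta_j(v)=-\Lambda_j(v)-(j-1)\log t\qquad\text{for }0<v\le t.
\]
Simple zeros depend smoothly on $v$, and $\tilde\gamma_j$ is continuous. Applying $-v\,d/dv$, from the left when $v=t$, gives $\gamma_j(v)=\tilde\gamma_j(v)$. This completes the proof. \qed

\begin{thebibliography}{99}

\bibitem{BC} A. Borodin and I. Corwin, Macdonald processes, \emph{Probab. Theory Related Fields} 158 (2014), 225--400.

\bibitem{Cue} C. Cuenca, Asymptotic formulas for Macdonald polynomials and the boundary of the $(q,t)$-Gelfand-Tsetlin graph, \emph{SIGMA} 14 (2018), 001.

\bibitem{FW} E. Friedman and L. Washington, On the distribution of divisor class groups of curves over a finite field, in \emph{Th\'eorie des nombres (Qu\'ebec, 1987)}, de Gruyter, 1989, 227--239.

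\bibitem{Ful} J. Fulman, A probabilistic approach toward conjugacy classes in the finite general linear and unitary groups, \emph{J. Algebra} 212 (1999), 557--590.

\bibitem{GM} V. Gorin and A. Marcus, Crystallization of random matrix orbits, \emph{Int. Math. Res. Not.} (2020), 883--913.

\bibitem{KS} H. T. Koelink and R. F. Swarttouw, On the zeros of the Hahn-Exton $q$-Bessel function and associated $q$-Lommel polynomials, \emph{J. Math. Anal. Appl.} 186 (1994), 690--710.

\bibitem{Lvo} N. Lvov, Quantitative universality for products of i.i.d. random matrices, arXiv:2609.10899.

\bibitem{Mac} I. G. Macdonald, \emph{Symmetric functions and Hall polynomials}, 2nd ed., Oxford University Press, 1995.

\bibitem{Mel} A. Mellit, Poincar\'e polynomials of character varieties, Macdonald polynomials and affine Springer fibers, \emph{Ann. of Math.} 192 (2020), 165--228.

\bibitem{MS} S. Mozgovoy and O. Schiffmann, Counting Higgs bundles and type $A$ quiver bundles, \emph{Compos. Math.} 156 (2020), 744--769.

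\bibitem{NVP} H. H. Nguyen and R. Van Peski, Universality for cokernels of random matrix products, \emph{Adv. Math.} 438 (2024), 109451.

\bibitem{OR} A. Okounkov and N. Reshetikhin, Correlation function of Schur process with application to local geometry of a random 3-dimensional Young diagram, \emph{J. Amer. Math. Soc.} 16 (2003), 581--603.

\bibitem{Ols} G. Olshanski, Macdonald polynomials and extended Gelfand-Tsetlin graph, \emph{Selecta Math.} 27 (2021), arXiv:2007.06261.

\bibitem{SW} W. Sawin and M. M. Wood, The moment problem for random objects in a category, arXiv:2210.06279.

\bibitem{Sch} O. Schiffmann, Indecomposable vector bundles and stable Higgs bundles over smooth projective curves, \emph{Ann. of Math.} 183 (2016), 297--362.

\bibitem{VP21} R. Van Peski, Limits and fluctuations of $p$-adic random matrix products, \emph{Selecta Math.} 27 (2021), 98.

\bibitem{VP23} R. Van Peski, Hall-Littlewood polynomials, boundaries, and $p$-adic random matrices, \emph{Int. Math. Res. Not.} (2023).

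\bibitem{Woo} M. M. Wood, Random integral matrices and the Cohen-Lenstra heuristics, \emph{Amer. J. Math.} 141 (2019), 383--398.

\end{thebibliography}

\end{document}
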